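# Sparse regular graphs without randomness: Level spacings and eigenvectors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We examine whether the fine spectral properties of random regular graphs can be obtained deterministically. For every fixed degree $d\ge3$, we construct in deterministic polynomial time $d$-regular expanders of logarithmic girth whose bulk eigenvalue spacings converge to those of the Gaussian Orthogonal Ensemble. Moreover, these graphs obey the Kesten–McKay law on intervals of length $n^{-1+\varepsilon}$. We also show that all their bulk eigenvectors are completely delocalized, and that almost all of them converge to Gaussian waves.

## 1. Introduction

Fix $d\ge3$ and put $q=d-1$. Consider a $d$-regular graph on $n$ vertices with adjacency matrix $A$. Let $\lambda_j,\psi_j$ be the eigenvalues and real orthonormal eigenvectors of $H=A/\sqrt q$. Let $m=m(z)$ be the root of $m^2+zm+1=0$ with positive imaginary part, and set
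$$\omega=-m/\sqrt q,\qquad m_d=\frac{m}{1-\omega^2},\qquad \rho(E)=\frac1\pi\operatorname{Im}m_d(E).$$
On the infinite regular tree the Green's function is $m_d\,\omega^{\operatorname{dist}(x,y)}$, and $\rho$ is the Kesten–McKay density. We study three phenomena in the bulk $I_\kappa=[-2+\kappa,2-\kappa]$.

(i) *Local law and delocalization.* Short intervals contain the number of eigenvalues predicted by $\rho$, and no eigenvector has a large coordinate.

(ii) *Level spacings.* On the scale $1/n$, the spectrum looks like $\mathrm{Sine}_1$, the bulk limit of the Gaussian Orthogonal Ensemble (GOE) with unit intensity.

(iii) *Gaussian eigenvectors.* Locally, $\sqrt n\,\psi_j$ looks like the Gaussian wave $\mathcal W_{\lambda_j}$. Here $\mathcal W_E$ is the centered Gaussian field on the tree with covariance $\operatorname{Im}(m_d\omega^{\operatorname{dist}(x,y)})/\operatorname{Im}m_d$, evaluated at $E$.

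Dumitriu and Pal [11] obtained a form of (i), on logarithmic scales, for random graphs of slowly growing degree. They recalled the conjectures (ii) of Jakobson, Miller, Rivin and Rudnick [17] and (iii) of Elon [12]. One of their motivations was that random graphs indicate what to expect of deterministic expanders.

The random problem is now well understood. For fixed degree, (i) is due to Bauerschmidt, Huang and Yau [6] and Huang and Yau [16]. Backhausz and Szegedy [4] proved (iii) up to the value of the variance. He, Huang and Wang [15] and OpenAI [22] recently proved (ii) and identified that variance. The proof in [15] rests on the loop equations of Bourgade and Huang [8].

The deterministic problem has remained at the logarithmic scale. Logarithmic girth gives a local law on intervals of length of order $1/\log n$ [14], sup norms that decay like a power of $\log n$ [9, 13], and, for expanders, quantum ergodicity [2]. Girth and expansion do not imply complete delocalization [1, 13]. Efficient constructions are known for graphs with optimal or nearly optimal *extreme* eigenvalues [10, 20, 23]. We know of no efficient deterministic construction of bounded degree expanders for which (ii), or (i) on nearly optimal scales, has been proved.

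We give one construction with all three properties.

**Theorem 1.** *Fix $d\ge3$ and $\kappa,\varepsilon>0$. There are $c>0$ and a deterministic algorithm which, given a large $n$ with $dn$ even, outputs in polynomial time a simple $d$-regular graph $\mathsf G_n$ on $n$ vertices with the following properties. Its girth is at least $c\log n$, and its second adjacency eigenvalue is at most $d-c$. For every interval $J\subset I_\kappa$ with $|J|\ge n^{-1+\varepsilon}$,*
$$\Big|\#\{j:\lambda_j\in J\}-n\int_J\rho\Big|\le n^{1-c}|J|.$$
*Every unit eigenvector with eigenvalue in $I_\kappa$ satisfies $\|\psi\|_\infty\le n^{-1/2+\varepsilon}$.*

Our main result is the following.

**Theorem 2.** *Let $I\subset I_\kappa$ be an interval and let $E$ be uniform on $I$. For the graphs $\mathsf G_n$, the point process $\sum_j\delta_{n\rho(E)(\lambda_j-E)}$ converges in distribution to $\mathrm{Sine}_1$. In particular, the empirical distribution of the unfolded gaps in $I$ converges to the GOE spacing distribution.*

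**Theorem 3.** *Let $F$ be a bounded Lipschitz function of the values on a ball of fixed radius in the tree. Let $\langle F\rangle_j$ be the average of $F(\sqrt n\,\psi_j)$ over all embeddings of this ball in $\mathsf G_n$. Then*
$$\frac1n\sum_{\lambda_j\in I_\kappa}\big|\langle F\rangle_j-\mathbb EF(\mathcal W_{\lambda_j})\big|\longrightarrow0 .$$

**Remark 1.** Since the graph is fixed, an average over the energy is needed in Theorem 2. The graphs are explicit in the algorithmic sense. We do not claim that they are Ramanujan, and we prove nothing about arithmetic graphs.

The known proofs for random graphs use the invariance of the uniform measure under resampling, and a single graph has no such invariance. Our proof depends instead on two facts.

(a) If half-edges are paired one at a time, a suitably regularized Green's function is nearly a martingale. A greedy rule can therefore pair all but about $\log\log n$ of them while keeping control down to the real axis.

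(b) Almost every pairing of the few remaining half-edges produces GOE statistics. These pairings can be enumerated.

Several ideas are borrowed. The greedy rule is the method of pessimistic estimators [24], with resolvent potentials in the spirit of [5]. Attaching trees to a partial graph comes from [6]. Section 4 adapts the entropy and heat flow method of [4, 15, 22] to a matrix that is deterministic apart from a small matching. The idea of combining rotations of Gaussian eigenvector values with rewiring is from [15, 22]. Here it gives a special unitary symmetry of the scattering matrix, and hence Dyson's circular ensemble directly. Reading a spectrum from a scattering matrix is classical in quantum chaos [7].

The paper is organized as follows. Section 2 collects the resolvent identities. Section 3 gives the greedy rule and proves Theorem 1. Section 4 treats a random matching. Theorems 2 and 3 are proved in Section 5.

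## 2. Green's functions of partial graphs

### 2.1. Basic definitions

We may assume $\varepsilon\le1/4$. Constants in $\lesssim$ and $O(\cdot)$ depend on $d,\kappa,\varepsilon$. We write $\|\cdot\|$ for the operator or Euclidean norm, and $\|\cdot\|_2$ for the Hilbert–Schmidt norm.

Let $\Gamma$ be a graph on $n$ vertices with degrees at most $d$. A vertex of degree $j$ carries $d-j$ *stubs*. Let $K$ be the number of stubs, which we call the *stage*. Let $B$ be the $n\times K$ incidence matrix of vertices and stubs. As an index of an $n\times n$ matrix, or in a distance, a stub stands for its vertex.

Let $\Pi$ project $\mathbb R^K$ onto $\mathcal K=\mathbf 1^\perp$. Matrices on $\mathcal K$ are extended by zero. Put
$$H_\Gamma=q^{-1/2}\big(A_\Gamma+B(1-\Pi)B^T\big).$$
Pairing the stubs by a perfect matching $\sigma$, viewed as a permutation matrix, gives $H=H_\Gamma+q^{-1/2}B\sigma\Pi B^T$.

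For $z=E+i\eta$ with $E\in I_{\kappa/2}$ and $0<\eta\le1$, define
$$G=\Big(H_\Gamma-z-\frac mqB\Pi B^T\Big)^{-1},\quad R=\frac G{m_d},\quad W=RB\Pi,\quad S=\omega(\Pi B^TW-\Pi).$$
Thus we attach a tree to each stub, except in the constant direction, on which all matchings agree. Set
$$s=\operatorname{tr}S/K,\qquad \tau=\operatorname{tr}S^2/K,\qquad \nu=\|S\|_2^2/K .$$

The Ward identity is
$$\operatorname{Im}G=G\big(\eta+q^{-1}(\operatorname{Im}m)B\Pi B^T\big)G^*.\tag{1}$$
Writing $W_x$ for a row of $W$, it gives
$$\|S\|\lesssim1,\quad \|W_x\|^2\lesssim|R_{xx}|,\quad \|W^*W\|_2\lesssim\|R\|_2,\quad \eta\|W\|_2^2\lesssim K.\tag{2}$$
Compress (1) to $\mathcal K$, take the trace, and use $1/m_d=-z-dm/q$. This gives
$$(\eta+\operatorname{Im}m)(1-\nu)=\eta\|W\|_2^2/K+O(|s|+1/K).\tag{3}$$

Let $f(x)=q^{-1/2}(x+\omega)/(1+\omega x)$, so that $f(0)=-m/q$ and $f(\pm1)=\pm q^{-1/2}$. For a real symmetric contraction $\Sigma$ on $\mathcal K$, put $R(\Sigma)=m_d^{-1}(H_\Gamma-z+Bf(\Sigma)\Pi B^T)^{-1}$. The resolvent identity gives
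$$\begin{aligned}R(\Sigma)&=R+\omega W\Sigma(1-S\Sigma)^{-1}W^T,\\ R(\Sigma)B\Pi&=W(1-\Sigma S)^{-1}(1+\omega\Sigma),\\ \Pi B^TR(\Sigma)B\Pi&=(1+S/\omega)(1-\Sigma S)^{-1}(1+\omega\Sigma).\end{aligned}\tag{4}$$
For a matching $\sigma$, the matrix $m_dR(\sigma)$ is the resolvent of the completed graph.

Now join just two stubs $a,b$, and mark the new quantities with a prime. The projection $\Pi_{ab}=\Pi-\Pi'$ has range $\operatorname{span}(\Pi e_a,\Pi e_b)$. The transposition of $a$ and $b$, restricted to this range, is
$$\sigma_{ab}=\Pi\Big(e_ae_b^T+e_be_a^T+\frac{(e_a+e_b)(e_a+e_b)^T}{K-2}\Big)\Pi .$$
Since $H_{\Gamma'}=H_\Gamma+q^{-1/2}B\sigma_{ab}B^T$, we have $R'=R(\sigma_{ab})$. Hence
$$R'=R+\omega WTW^T,\qquad S'=\Pi'(S+STS)\Pi',\qquad T=\sigma_{ab}(1-S\sigma_{ab})^{-1}.\tag{5}$$

### 2.2. The starting graph

Take one of Morgenstern's explicit cubic Ramanujan graphs of logarithmic girth [21], with between $n/C$ and $n/10$ vertices. Subdivide each edge by at least $4$ and at most $C'$ vertices, so that the resulting graph $\Gamma_0$ has exactly $n$ vertices. It is an expander with $K_0\ge0.9n$ stubs. Every $d$-regular graph containing it has spectral gap at least $c$.

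Let $L=\lfloor c_0\log n\rfloor$, with $c_0=c_0(d)$ so small that $\Gamma_0$ has girth greater than $2L$. For any partial graph define
$$P_{xy}=\omega^{\operatorname{dist}(x,y)}\mathbf 1\{\operatorname{dist}(x,y)\le L\},\qquad D=R-P .$$

**Lemma 4.** *For $\Gamma_0$ we have $\|R\|\lesssim1$, $\max|D_{xy}|\lesssim2^{-3L/10}$, $|\tau|\le1+o(1)$ and $\operatorname{Re}\tau\le1-c$.*

*Proof.* Suppose $\|u\|=1$ and $\|G^{-1}u\|=\delta$. Taking the imaginary part of $u^*G^{-1}u$ gives $\|\Pi B^Tu\|^2\lesssim\delta$. So $u=\alpha\mathbf 1+u_1+O(\sqrt\delta)$, where $u_1$ lives on vertices without stubs. These can only be branch vertices.

We have $G^{-1}\mathbf 1=(d/\sqrt q-z)\mathbf 1$. Evaluating $G^{-1}u$ on the vertices at distance at least two from the branch vertices gives $|\alpha|\sqrt n\lesssim\sqrt\delta$. Evaluating it on the neighbors of the branch vertices then gives $\|u_1\|\lesssim\sqrt\delta$. Hence $\delta\gtrsim1$.

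Let $G^0=(A_\Gamma/\sqrt q-z-(m/q)BB^T)^{-1}$. Then $G^0_{xy}/m_d$ is the sum of $\omega^{\text{length}}$ over nonbacktracking paths from $x$ to $y$. There are $O(2^{\ell/5})$ such paths of length $\ell$ from any vertex, and $|\omega|\le2^{-1/2}$. So the series converges absolutely, with bounded row sums, and equals $P_{xy}+O(2^{-3L/10})$.

Also $G^{-1}-(G^0)^{-1}=\beta rr^T/K$, with $r=B\mathbf 1$ and $\beta=O(1)$. Two applications of the resolvent identity, with $\|G\|\lesssim1$, give $G_{xy}-G^0_{xy}=O(1/n)$.

By (3), $|\tau|\le\nu\le1+o(1)$. A positive fraction of the stubs have other stubs at distances one and two. The corresponding entries of $S$ are $\omega^2+o(1)$ and $\omega^3+o(1)$. Since $|\operatorname{Im}\omega|\gtrsim1$, these cannot both be close to the real axis. Thus $\nu-\operatorname{Re}\tau\ge c$. ∎

## 3. The greedy construction and the local law

This section is the most technical one, so we first give an outline.

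*Step 1.* Keep the stubs far apart (Section 3.1).

*Step 2.* Define a potential whose smallness controls the Green's function (Section 3.2).

*Step 3.* Show that a random pairing step barely increases it (Section 3.3).

*Step 4.* Choose the steps greedily and deduce Theorem 1 (Section 3.4).

Choose $\gamma\le1/100$ so that $2^{-3L/10}\le(dn)^{-3\gamma}$, and put $\theta=\theta_K=K^{-\gamma}$. Let $h_*=\lfloor n^{\varepsilon/2}\rfloor$. Let $K_1$ and $K_2$ be even integers nearest to $n^{\varepsilon\gamma/200}$ and $\log\log n$. The even integer $p$ is large in terms of $\gamma$ and $\varepsilon$. All stages considered exceed a large constant.

### 3.1. Distances between stubs

Call a pair of stubs *admissible* if their distance exceeds $2L$. We join only admissible pairs, so the girth stays above $2L$. In this section $\mathbb E$ is the average over one uniformly chosen admissible pair $(a,b)$.

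With $\chi=1/(100d)$, let
$$Y_a=\sum_{b\ne a}\chi^{1+\operatorname{dist}(a,b)}\le\frac1{99},\qquad Y=\sum_aY_a,\qquad \widetilde Y=Yn^{1/2}K^{-3/2}.$$
Initially $\widetilde Y\le1/10$. Our construction will maintain $\widetilde Y\le1$ for $K\ge K_1$, and we assume this from now on.

For small $c_0$, all pairs are then admissible once $K\le n^{1/4}$, and this persists at later stages. For $K\ge n^{1/4}$, a ball of radius $2L$ contains at most $K^{1/4}$ stubs. So at every stage each stub has at most $K^{1/4}$ inadmissible partners, and
$$\sum_a|P_{xa}|\lesssim K^{1/4},\qquad \sum_a|P_{xa}|^2\lesssim\log K,\qquad \sum_a|P_{xa}|^3\lesssim1.\tag{6}$$
Finally, $Y'\le Y-2Y_a-2Y_b+2Y_aY_b+2\chi^{1+\operatorname{dist}(a,b)}$. Therefore $\mathbb EY'\le(1-3.5/K)Y$, and
$$\mathbb E\widetilde Y'\le\widetilde Y.\tag{7}$$

### 3.2. The potential

We use the net of points $z=E+i\eta_h$, where $E\in n^{-30}\mathbb Z\cap I_{\kappa/2}$, $\eta_0=n^{-10}$, and $\eta_h=h/n$ for $1\le h\le h_*$. Fix one such point, and define four quantities.

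First, a *site* is either a stub, with weight $1$, or, as long as $K\ge K_1$, a vertex, with weight $1/n$. Write $\sum^*$ for weighted sums over sites, and put
$$\Psi=\sum\nolimits^*_{x,y}|D_{xy}|^p .$$

Second, for $g\in\{s,\tau,\nu\}$, let $M^g$ be the sum of $g'-\mathbb Eg'$ over the steps taken so far.

Third, put $\Upsilon=0$ if $K>h^{1/2}$. Otherwise put
$$\Upsilon=b_K\sum_{x,y\text{ stubs}}\|S(e_x-e_y)\|^{2p},\qquad b_K=h^{-\gamma p/32}\Big(\frac{h^{1/2}}{\max(K,h^{1/4})}\Big)^{\gamma p/4}.$$

Fourth, put $\Theta=0$ if $K\ge K_1$. Otherwise, with the superscript $(1)$ referring to stage $K_1$, put
$$\Theta=\frac1n\sum_{x,y}\chi^{\operatorname{dist}^{(1)}(x,y)}|R_{xy}-R^{(1)}_{xy}|^2 .$$

The potential is
$$\Phi=\frac{\Psi}{\Lambda_K\theta^{9p/8}}+K^{p/8}\sum_g|M^g|^p+\Big(\frac{K^{1-\gamma/4}\|R\|_2^2}{n^2}\Big)^p+\Upsilon+\frac\Theta\theta .$$
Here $\Lambda_K$ is the product, over the earlier stages $J$, of $1+C_p\big(\theta_J^{1/2}+(J/n)^{1/(2p)}\big)/J$, with $C_p$ a large constant. Note that $1\le\Lambda_K\lesssim1$.

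Call $z$ *good* at stage $K$ if $\Phi<1$ at this and all earlier stages. Set $\Phi^*=\Phi$ if $z$ is good, and $\Phi^*=1$ otherwise.

**Lemma 5.** *If $z$ is good at stage $K$, then:*

(i) *$|D_{xy}|\le\theta$ for all sites $x,y$;*

(ii) *$\|R\|_2^2\le n^2K^{-1+\gamma/4}$, $\Theta\le\theta$, and $n^{-1}\sum_x|R_{xx}-1|^2\lesssim\theta$;*

(iii) *$|s|\lesssim\theta^2$ and $|\tau|\lesssim(K/n)^{1/2}+\theta$;*

(iv) *$\nu\lesssim\theta$ if $K\le h^{1/2}$, and $\|S\|\le h^{-\gamma/128}$ if $K\le h^{\gamma/64}$.*

*Proof.* Parts (i) and (ii) follow from $\Phi<1$, once $p$ is so large that $\theta_{K_1}^{p/8}\ll n^{-2}$.

By (i) and (6), the entries $S_{aa},S_{ab},S_{bb}$ are $O(\theta)$ for an admissible pair. Hence
$$T=\Pi\big(e_ae_b^T+e_be_a^T+S_{bb}e_ae_a^T+S_{aa}e_be_b^T+\mathcal E\big)\Pi.\tag{8}$$
Here $\mathcal E$ is supported on $\{a,b\}^2$, and its entries are $O(e)$, where
$$e=|S_{ab}|+\theta|S_{aa}|+\theta|S_{bb}|+1/K .$$
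The matrix $\Pi$ annihilates $\mathbf 1\mathbf 1^T$, and $\sum_b|S_{ab}|\lesssim\sqrt K$. So the Schur test gives, in operator norm,
$$\mathbb ET=\frac{2s}K\Pi+O(\theta^2/K),\qquad \mathbb E\Pi_{ab}=\frac2K\Pi+O(K^{-7/4}).\tag{9}$$

Since $\|\Pi_{ab}S\Pi_{ab}\|\lesssim\theta$, formula (5) gives
$$\begin{aligned}\operatorname{tr}S'&=\operatorname{tr}S-\operatorname{tr}\Pi_{ab}S+\operatorname{tr}TS^2+O(\theta^2),\\ \operatorname{tr}S'^2&=\operatorname{tr}S^2-2\operatorname{tr}\Pi_{ab}S^2+2\operatorname{tr}TS^3+\operatorname{tr}(TS^2)^2+O(\theta),\\ \|S'\|_2^2&=\|S\|_2^2-2\|S\Pi_{ab}\|_2^2+2\operatorname{Re}\operatorname{tr}TSS^*S+\|STS\|_2^2+O(\theta).\end{aligned}$$
By (8), $\mathbb E\operatorname{tr}(TS^2)^2=2\tau^2+O(\theta)$ and $\mathbb E\|STS\|_2^2=2\nu^2+O(\theta)$.

Now sum over the steps, using (9) and $|M^g|\le K^{-1/8}$. In the time $t=\log(K_0/K)$ we obtain
$$\begin{aligned}\tau(t)&=\tau(0)+\textstyle\int_0^t(\tau^2-\tau)+O(\theta),\\ \nu(t)&=\nu(0)+\textstyle\int_0^t(\nu^2-\nu)+O(\theta),\\ s(t)&=s(0)+\textstyle\int_0^t\tau s+O(\theta^2).\end{aligned}$$

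Along the flow $\dot\tau=\tau^2-\tau$, the ratio $\tau/(1-\tau)$ is multiplied by $e^{-t}$. By Lemma 4, this ratio is initially bounded and has real part at least $-1/2-o(1)$. So $|\tau|\le1/10$ after a bounded time. From then on the flow contracts, which gives the bound on $\tau$. In particular $\int|\tau|\,dt\lesssim1$, and Gronwall's inequality gives the bound on $s$.

For (iv), consider the stage $K_h$ with $K_h^{1-\gamma/4}\approx C_1h$. For large $C_1$, part (ii) gives $\eta\|G\|_2^2\le\frac12\operatorname{Im}\operatorname{tr}G$ there. By (1), $\|W\|_2^2\gtrsim n$. By (3), $1-\nu\gtrsim K_h^{-\gamma/4}$, which is much larger than $\theta_{K_h}$.

The equation for $\nu$ now makes $1-\nu$ grow exponentially in $t$, so $\nu\le1/2$ by the stage $h^{3/4}$. After that $\nu\lesssim(K/h^{3/4})^{1/4}+\theta$. This proves the first claim.

If $K\le h^{1/4}$, then $\Upsilon<1$ gives $\|S(e_x-e_y)\|^2\le h^{-\gamma/32}$ for all stubs $x,y$. Since $\|S\|_2^2=(2K)^{-1}\sum_{x,y}\|S(e_x-e_y)\|^2$, the second claim follows. ∎

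### 3.3. One step

**Lemma 6.** *There is $c_1>0$, depending only on $\gamma$, such that*
$$\mathbb E(\Phi^*)'\le\Phi^*+O(K^{-c_1p})+O(\theta/K)\,\mathbf 1\{K\le K_1\}.$$

*Proof.* We may assume that $z$ is good, and we treat the five terms of $\Phi$ in turn. By (9) and Lemma 5,
$$\|\mathbb ET\|\lesssim\theta^2/K.\tag{10}$$
This remains true if the pairs containing one or two given stubs are discarded. We use repeatedly the inequality
$$|u+v|^p\le|u|^p+p|u|^{p-2}\operatorname{Re}\langle u,v\rangle+C(|u|^{p-2}|v|^2+|v|^p).\tag{11}$$

*The term $\Psi$.* Put $\varrho=K/n$ and $\Xi=\Psi/K+K^{1-p/2}$. For a site $x$, write $W_{xa}=P_{xa}+\widetilde D_{xa}$. Then $|\widetilde D_{xa}|\lesssim\theta$. Since $\Pi$ only subtracts an average, Jensen's inequality and (6) give
$$\mathbb E\sum\nolimits^*_x|\widetilde D_{xa}|^p+\mathbb E|S_{aa}|^p\lesssim\Xi,\qquad \mathbb Ee^p\lesssim\theta\,\Xi .$$

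From now on, sums run over the sites that survive the step. The sum $\sum^*_x|P_{xa}|^{p/4}$ is $O(Y_a+1/n)$, and it vanishes if $K<K_1$. So it is bounded, and its mean is $O(\varrho^{1/2})$.

Admissibility gives
$$P'_{xy}-P_{xy}=\omega(P_{xa}P_{yb}+P_{xb}P_{ya})+O(q^{-L/2}),$$
and also $|P'_{xy}-P_{xy}|\le|P_{xa}P_{yb}|+|P_{xb}P_{ya}|$. Write
$$\Delta=D'_{xy}-D_{xy}=\Delta^\sharp+\Delta^\flat,\qquad \Delta^\flat=\omega(S_{bb}P_{xa}P_{ya}+S_{aa}P_{xb}P_{yb}).$$
Recall that $\|W_x\|\lesssim1$ for sites. From (5), (6), (8) and (10) we get
$$|\mathbb E\,\Delta\mathbf 1\{x,y\text{ survive}\}|\lesssim\theta^2/K,\qquad \mathbb E|\Delta^\sharp|^2\lesssim\theta^3/K .$$

The leading products $P_{xa}P_{yb}$ cancel in $\Delta$, up to $O(q^{-L/2})$. Up to exchanging $a,b$ or $x,y$, every remaining term is bounded by one of
$$(|P_{xa}|+|\widetilde D_{xa}|)|\widetilde D_{yb}|,\qquad |S_{bb}W_{xa}W_{ya}|,\qquad e|W_{xi}W_{yj}|\quad(i,j\in\{a,b\}).$$
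The law of $(a,b)$ is at most twice the product law. Hence
$$\mathbb E\sum\nolimits^*_{x,y}|\Delta|^p\lesssim(\varrho^{1/2}+\theta)\,\Xi+K^2\theta^{2p}.$$

For the remaining term of (11), Young's inequality gives
$$\begin{aligned}|D_{xy}|^{p-2}|S_{bb}P_{xa}P_{ya}|^2\lesssim{}&\varrho^{1/(2p)}|P_{xa}P_{ya}|^{3/2}|D_{xy}|^p\\&+\varrho^{-1/4}|P_{xa}P_{ya}|^{p/4}|S_{bb}|^p .\end{aligned}$$
By (6), the right side sums in mean to $O(\varrho^{1/(2p)}\Xi)$. Finally,
$$|D|^{p-1}\theta^2+|D|^{p-2}\theta^3\lesssim\theta^{1/2}|D|^p+\theta^{5p/4}.$$
Inserting these bounds in (11), we find
$$\mathbb E\Psi'\le\Big(1+C_p\frac{\theta^{1/2}+\varrho^{1/(2p)}}K\Big)\Psi+CK^2\theta^{5p/4}.$$
The factor is absorbed by $\Lambda_K$. So the first term of $\Phi$ gains $O(K^2\theta^{p/8})$ in mean.

*The terms $M^g$.* Their increments have mean zero. They are $O(1/K)$, because $S'-S$ has bounded rank and norm. By (11) and Young's inequality,
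$$\mathbb E|M'|^p\le(1+K^{-5/4})|M|^p+CK^{-3p/8}.$$
The weight $K^{p/8}$ absorbs the factor, and the gain is $O(K^{-p/4})$.

*The term $\|R\|_2$.* We have $\|W\|_2^2\lesssim n$. By (2), (8) and (10), the increment $\Delta=R'-R$ satisfies
$$\|\Delta\|_2\lesssim\|R\|_2,\quad \|\mathbb E\Delta\|_2\lesssim\frac{\theta^2}K\|R\|_2,\quad \mathbb E\|\Delta\|_2^2\lesssim\frac{n^2}{K^2}+\frac{\theta^2}K\|R\|_2^2 .$$
For $u=K^{1-\gamma/4}\|R\|_2^2/n^2$, it follows that
$$\mathbb E(u')^p\le(1-p/K)u^p+Cu^{p-1}K^{-1-\gamma/4}\le u^p+CK^{-\gamma p/4}.$$

*The term $\Upsilon$.* On the step at which it is switched on, it is $O(K^{2-\gamma p/16})$. Afterwards all pairs are admissible.

Let $\phi=S(e_x-e_y)$. Its entries are $O(\theta)$. If $x,y$ survive, then $\phi'=\Pi'(1+ST)\phi$. For an upper bound we may use this formula for every pair $(a,b)$. Write
$$\|\phi'\|^2=\|\phi\|^2(1-u+v),\qquad u=\|\Pi_{ab}\phi\|^2/\|\phi\|^2\in[0,1].$$
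Then $\mathbb Eu=2/(K-1)$, and
$$v\|\phi\|^2=2\operatorname{Re}\langle\phi,ST\phi\rangle+\|\Pi'ST\phi\|^2+O(\theta\|\Pi_{ab}\phi\|^2).$$
By (8), (10) and $\nu\lesssim\theta$, we have $|v|\lesssim1$ and $|\mathbb Ev|+\mathbb Ev^2\lesssim\theta/K$. Thus
$$\mathbb E(1-u+v)^p\le\mathbb E(1-u)^p+C\theta^{1/2}/K .$$
The right side is always at most $1$. If $\|\phi\|^2\ge\theta$, then $u\lesssim\theta$, and it is at most $1-p/K$. Consequently
$$\mathbb E\|\phi'\|^{2p}\le\min\big\{\|\phi\|^{2p},\ (1-p/K)\|\phi\|^{2p}+p\theta^p/K\big\}.$$
Use the second bound while $b_K$ increases, and the first afterwards. The gain is $O(K^{1-7\gamma p/8})$.

*The term $\Theta$.* The increment of $R_{xy}$ has mean $O(\theta^2\|W_x\|\|W_y\|/K)$ and second moment $O(\theta^2\|W_x\|^2\|W_y\|^2/K)$. By (2) and Lemma 5(ii), $\sum_x\|W_x\|^4\lesssim n$. Hence $\mathbb E\Theta'\le\Theta+C\theta^2/K$. ∎

### 3.4. The algorithm and the proof of Theorem 1

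Start from $\Gamma_0$. The algorithm has three phases.

1. While $K>K_1$, join an admissible pair that minimizes the next value of $\widetilde Y+\sum_z\Phi^*(z)$.
2. While $K>K_2$, join a pair that minimizes the next value of $\sum_z2^{-h}\Phi^*(z)$, where $z=E+i\eta_h$.
3. Pair the last $K_2$ stubs as described in Section 5.4.

The net has at most $n^{32}$ points, and $\|G\|\le n^{10}$ on it. So all these quantities can be computed to accuracy $2^{-n}$ in polynomial time. Errors of that size do not affect any estimate.

A minimum is at most an average. By Lemma 4, $\Phi$ is initially $O(n^{-c_1p})$, after decreasing $c_1$. By (7) and Lemma 6, the objective of phase 1 therefore stays below $1/10+o(1)$, provided $p$ is large. Thus $\widetilde Y\le1$ throughout phase 1, and every point of the net is good at stage $K_1$.

In the same way, at the end of phase 2 and for each fixed $h$,
$$\text{the average of }\Phi^*(E+i\eta_h)\text{ over }E\text{ is }O(2^h\theta_{K_2})=o(1).\tag{12}$$

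*Proof of Theorem 1.* Girth and expansion were established above, whatever phase 3 does. Take $\eta=h_*/n$. At stage $K_1$, Lemma 5 gives $\|S\|\le n^{-c}$ and $|R_{xx}-1|\le n^{-c}$.

Let $\sigma$ be the matching that completes the graph of that stage. By (2) and (4),
$$|R(\sigma)_{xx}|\lesssim1,\qquad |\operatorname{tr}R(\sigma)-\operatorname{tr}R|\lesssim\|W\|_2^2\lesssim nK_1/h_* .$$
So the resolvent of $H$ at $E+i\eta$ has bounded diagonal, and its normalized trace is $m_d+O(n^{-c})$. By continuity this holds for all $E\in I_{2\kappa/3}$.

The first bound gives $\psi_j(x)^2\le\eta\operatorname{Im}(H-\lambda_j-i\eta)^{-1}_{xx}\lesssim\eta$. It also shows that bulk intervals of length $\eta$ contain $O(n\eta)$ eigenvalues. Integrating the imaginary part of the trace over $J$ then gives the counting estimate, with error $O(n^{1-c}|J|+n\eta\log n)$. ∎

## 4. Gaussian values on a random matching

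This section concerns only the last $K$ stubs. Let $K\to\infty$, let $E=E_K$ converge to a point of $(-2,2)$, and let $M$ be a deterministic real symmetric $K\times K$ matrix. Let $\mathsf J$ swap the two coordinates of $\mathbb R^2$. Put
$$\widehat G=(M-m/q)^{-1},\qquad S=\omega(\widehat G/m_d-1),$$
$$\mathcal L=\{(x,-\sqrt qMx):x\in\mathbb R^K\}\subset(\mathbb R^2)^K,\qquad \Omega=\operatorname{Im}[m_d(1+\omega\mathsf J)].$$
The eigenvalues of $\Omega$ are $\operatorname{Im}m/|1\mp\omega|^2$.

**Proposition 7.** *Suppose $\sum_{a,b}|S_{ab}|^3=o(K)$ and $\operatorname{tr}S^2=o(K)$. Fix $\ell$ and $C_0$, and let $\sigma$ be a uniform perfect matching. With probability tending to one, the following holds uniformly over all $\varphi\in(\mathbb R^K)^\ell$ with*
$$\|\varphi\|^2\le C_0K,\qquad \operatorname{dist}\big((\varphi,\sigma\varphi),\mathcal L^\ell\big)\le C_0 .$$
*The empirical law of $(\varphi_a,\varphi_{\sigma a})$ is within $o(1)$, in the bounded Lipschitz metric, of a Gaussian law with mean $(b,b)$ and covariance $\Omega\otimes\Sigma$, for some $b$ and some $\Sigma\ge0$.*

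*Proof.* We use the following case of the main theorem of [3]. For bounded deterministic $S$, the diagonal part of any fixed alternating product of $\sigma$ and $S-\operatorname{diag}S$ has Hilbert–Schmidt norm $o(\sqrt K)$ in probability. Here $\operatorname{diag}S$ is itself negligible. We discard an event of probability $o(1)$, so that this holds for every product.

Suppose the proposition fails. By compactness, along a subsequence there are events of probability $e^{-o(K)}$, and vectors $\varphi=\varphi(\sigma)$, whose empirical laws converge on these events to a law $\mu_*$ not of the stated form. We condition on these events. We write $\operatorname{Ent}$ for differential entropy.

*Step 1. Noise.* Fix a small $\alpha>0$, put $r=1-\alpha$, and let $\mathcal G=(M+f(r\sigma))^{-1}$. As in (4),
$$\mathcal G=m_d(1+S/\omega)(1-r\sigma S)^{-1}(1+\omega r\sigma).$$
We have $-\operatorname{Im}f(\pm r)\asymp\alpha$. Hence $\mathcal G$ and $(1-r\sigma S)^{-1}$, as functions of $r$, are bounded and analytic in a fixed complex neighborhood of $[0,1-\alpha]$. Apply [3] to their Taylor coefficients, and then Vitali's theorem. This gives
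$$\log|\det\mathcal G|=\log|\det\widehat G|+\tfrac K2\log|1-\omega^2r^2|+o(K).$$
It also shows that the blocks of $\mathcal G$ on the pairs $\{a,\sigma a\}$ equal $m_d(1+\omega r\mathsf J)+o(1)$ in mean square.

Let $N=\sqrt\alpha\operatorname{Re}(\mathcal G\xi)$, where $\xi$ has independent standard Gaussian real and imaginary parts. Its covariance $\alpha\operatorname{Re}(\mathcal G\mathcal G^*)$ has norm $O(1/\alpha)$ and is comparable to $\operatorname{Im}\mathcal G$. So for all but $o(K)$ indices $a$, the covariance of $(N_a,N_{\sigma a})$ lies between two positive constants independent of $\alpha$.

Use $\det\operatorname{Re}(\mathcal G\mathcal G^*)\ge|\det\mathcal G|^2$ and $(M+\sigma/\sqrt q)\mathcal G=1+O(\alpha)\mathcal G$. We obtain
$$\begin{aligned}\operatorname{Ent}(N\mid\sigma)&\ge\tfrac K2\log(2\pi e\alpha)+\log|\det\widehat G|+\tfrac K2\log|1-\omega^2r^2|-o(K),\\ \mathbb E\|(M+\sigma/\sqrt q)N\|^2&\le\alpha K(1+O(\sqrt\alpha)).\end{aligned}\tag{13}$$
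From now on $N$ denotes $\ell$ independent copies.

*Step 2. A lower bound on entropy.* Let $(\varphi_1,\varphi_2)$ be the projection of $(\varphi,\sigma\varphi)$ on $\mathcal L^\ell$. Fix $t,\delta>0$ and an independent standard Gaussian vector $\xi'$. Put
$$x=\varphi_1+tN,\qquad y=\varphi_2+t\sigma N+\delta\xi',\qquad \widetilde x=(x,-\sqrt qMx)\in\mathcal L^\ell .$$

Given $\sigma$, the empirical law of $(x_a,x_{\sigma a})$ concentrates, because the covariance of $N$ is bounded. After a further conditioning of probability $e^{-o(K)}$, it converges to a deterministic $\mathsf J$-symmetric law $\mu^\alpha$. The laws $\mu^\alpha$ have bounded second moments, and each is a convolution with one fixed nondegenerate Gaussian. So along a sequence $\alpha\to0$ we have $\mu^\alpha\to\mu$ and $\operatorname{Ent}\mu^\alpha\to\operatorname{Ent}\mu$. The law $\mu$ is within $O(t)$ of $\mu_*$. By (13), the mean empirical law of $\widetilde x_a$ also tends to $\mu$. Here and below, $K\to\infty$ first and then $\alpha\to0$.

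Color the stubs with finitely many colors. By Stirling's formula, the fraction of matchings whose color pairs have empirical law $\pi$ is $\exp(-\frac K2\mathcal I(\pi)+O(\log K))$, where $\mathcal I$ is mutual information. Color $a$ by a finite quantization of $(x_a,y_a)$, and refine the quantization after $K\to\infty$. This shows that $\mathcal I(\sigma;(x,y))/K$ is asymptotically at least half the mutual information between $(u,v+\delta\xi_1)$ and $(v,u+\delta\xi_2)$. Here $(u,v)\sim\mu^\alpha$, and $\xi_1,\xi_2$ are independent standard Gaussians.

That mutual information is at least $\operatorname{Ent}\mu^\alpha-\ell\log(2\pi e\delta^2)$. Hence
$$\operatorname{Ent}(x,y)\ge\operatorname{Ent}(tN\mid\sigma)+\tfrac K2\operatorname{Ent}\mu^\alpha-o(K).$$
On the other hand, $y+\sqrt qMx=t\sqrt q(M+\sigma/\sqrt q)N+\delta\xi'$. The Gaussian upper bound on entropy and (13) give
$$\operatorname{Ent}(x,y)\le\operatorname{Ent}x+\tfrac{\ell K}2\log\big(2\pi e\,[qt^2\alpha(1+O(\sqrt\alpha))+\delta^2]\big).$$

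Let $w\in\mathcal L^\ell$ be an independent Gaussian vector whose $\ell$ first components are independent, each with covariance
$$\operatorname{Im}\widehat G=(\operatorname{Im}m/q)\widehat G\widehat G^* .$$
We measure entropy on $\mathcal L^\ell$ through the first component. For $s\ge0$ put $\mu_s=\mu*\mathcal N(0,s\Omega\otimes1)$ and
$$\mathcal D_K(s)=\frac{\operatorname{Ent}(\widetilde x+\sqrt s\,w)-\operatorname{Ent}w}K,\qquad \mathcal D(s)=\frac{\operatorname{Ent}\mu_s-\operatorname{Ent}\mathcal N(0,\Omega\otimes1)}2 .$$
Since $\det\Omega=(\operatorname{Im}m)^2/|1-\omega^2|^2$,
$$\operatorname{Ent}w-\tfrac K2\operatorname{Ent}\mathcal N(0,\Omega\otimes1)=\ell\Big(\log|\det\widehat G|+\tfrac K2\log\frac{|1-\omega^2|}q\Big).$$
Combining the last displays with (13), and letting $\delta\to0$, we get
$$\liminf\mathcal D_K(0)\ge\mathcal D(0).\tag{14}$$

*Step 3. Heat flow.* Give $\mathbb R^2$ the norm $|v-\omega u|^2/\operatorname{Im}m$, with matrix $Q$. For this norm $w$ is the standard Gaussian on $\mathcal L^\ell$. Direct computation gives
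$$Q+\mathsf JQ\mathsf J=\Omega^{-1},\qquad \mathcal P_{ab}=\delta_{ab}\,\Omega Q+O(|S_{ab}|),$$
where $\mathcal P$ is the orthogonal projection on $\mathcal L$. The matrix $\Omega Q$ has positive eigenvalues with sum one.

Apply a smooth compactly supported vector field $\mathsf F$ on $\mathbb R^{2\ell}$ to each coordinate of $\widetilde x+\sqrt s\,w$. De Bruijn's identity and integration by parts on $\mathcal L^\ell$ give
$$2K\mathcal D_K'(s)\ge\mathbb E\Big[-2\sum_a\operatorname{tr}(\mathcal P_{aa}\nabla\mathsf F_a)-\|\mathsf F\|^2+\|\mathcal P^\perp\mathsf F\|^2\Big].$$
Let $\mathsf s$ be the gradient of the log density of $\mu_s$. After division by $K$, the first two terms tend to
$$\int(2\mathsf s^T\Omega Q\mathsf F-\mathsf F^TQ\mathsf F)\,d\mu_s .$$
Let $\mathsf F\to\Omega\mathsf s$ in $L^2(\mu_s)$. The limit is $\int\mathsf s^T\Omega Q\Omega\mathsf s\,d\mu_s$. By $\mathsf J$-symmetry this equals $\frac12\int\mathsf s^T\Omega\mathsf s\,d\mu_s=2\mathcal D'(s)$. Thus $\liminf\mathcal D_K'(s)\ge\mathcal D'(s)$.

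However, $\mathcal D_K(s)\le\frac\ell2\log(s+C)$ and $\mathcal D(s)\ge\frac\ell2\log s$. By (14) and Fatou's lemma, equality must therefore hold for almost every $s$. Fix such an $s>0$. Then $K^{-1}\mathbb E\|\mathcal P^\perp\mathsf F\|^2$ tends to zero along a subsequence as $\mathsf F\to\Omega\mathsf s$.

*Step 4. The case of equality.* Condition on $\widetilde x$ and expand $\mathsf F$ in Hermite polynomials of $w$. Different degrees contribute orthogonally to $\mathbb E\|\mathcal P^\perp\mathsf F\|^2$.

In degrees at least two, the covariance of coordinates $a\ne b$ is $O(|S_{ab}|^2)$. Here we omit the $o(K)$ indices with $S_{aa}$ not small. So the off-diagonal blocks of $\mathcal P^\perp$ contribute $O(\sum|S_{ab}|^3)=o(K)$. Its diagonal blocks are uniformly positive. Hence these degrees vanish in the limit. This means that $\Omega\mathsf s$ is affine, so $\mu_s$ is Gaussian.

Let $\mathsf L$ be any $2\times2$ block of the linear part of $\Omega\mathsf s$. Degree one gives $\|\mathcal P^\perp\mathsf L\mathcal P\|_2^2=o(K)$. In the complex coordinate $\zeta=v-\omega u$, we have $\mathcal L=\{\zeta:\bar\zeta=\mathcal U\zeta\}$, where
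$$\mathcal U=1+2i(\operatorname{Im}m/q)\widehat G=u_0+u_1S$$
is unitary. Here $u_1\ne0$ and $|u_0|^2=1-4(\operatorname{Im}m)^2|m_d|^2/q<1$. In particular $S^{-1}$ is bounded.

Write $\mathsf L\zeta=a\zeta+b\bar\zeta$. The condition becomes
$$\|b\,\mathcal U^2+(a-\bar a)\mathcal U-\bar b\|_2^2=o(K).$$
This matrix has the form $\beta_0+\beta_1S+\beta_2S^2$. Its trace gives $\beta_0=0$, since $\operatorname{tr}S$ and $\operatorname{tr}S^2$ are $o(K)$. Dividing by $S$ and repeating gives $\beta_1=\beta_2=0$. So $b=0$ and $a$ is real.

Every block $\mathsf L$ is therefore scalar, and the covariance of $\mu_s$ has the form $\Omega\otimes\Sigma$. Hence $\mu$ is Gaussian of the stated form. Letting $t\to0$ shows the same for $\mu_*$, which is a contradiction. ∎

## 5. Level spacings and eigenvectors

We first replace phase 3 by a uniformly random matching. Let $E$ be uniform on $I$. Let $X$ be the union of two independent, uniformly embedded balls of the radius appearing in Theorem 3. Put $x_j=n(\lambda_j-E)$.

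By (12) and Lemma 6, for fixed $h$ and fixed large even $K$, the net point nearest to $E+i\eta_h$ is good at stage $K$ with probability
$$1-O(\theta_K)-o(1).\tag{15}$$

With probability $1-O(1/n)$, the energy $E$ is at distance at least $n^{-2}$ from the spectrum of $H_\Gamma$. In that case the resolvent identity and $\|S\|\lesssim1$ give $\|G(E+i\eta)\|\lesssim n^4$ for all $\eta\ge0$. So the conclusions of Lemma 5 for $h=0$ hold at the real point $E$ as well.

### 5.1. A unitary symmetry

Fix a large odd $k$, and let $\Gamma$ be the graph at stage $k+1$, so that $\dim\mathcal K=k$. Equivalently, $\Gamma$ arises from the completed graph by opening $(k+1)/2$ of its last $K_2/2$ edges at random. Label the stubs at random so that these edges form a fixed matching $\sigma_0$. Given $\Gamma$, the labeling is uniform.

With $m=m(E)$ and $\operatorname{Im}\zeta>0$, define
$$G^{\rm a}(\zeta)=(H_\Gamma-E-\zeta/n-mB\Pi B^T)^{-1},$$
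$$\mathsf W=G^{\rm a}B\Pi,\qquad U=1+2i(\operatorname{Im}m)\Pi B^T\mathsf W .$$
The scattering matrix $U(\zeta)$ is a symmetric contraction on $\mathcal K$. Let $\mathsf W_X$ consist of the rows of $\mathsf W$ indexed by $X$.

**Lemma 8.** *Given $E$, any subsequential limit law of $(U,\mathsf W_X)$ is invariant under $(U,\mathsf W_X)\mapsto(VUV^T,\mathsf W_XV^T)$ for all $V\in SU(k)$.*

*Proof.* Let $\mathfrak g(\zeta)$ be the compression of $(H-E-\zeta/n)^{-1}$ to $\mathcal K\oplus\mathbb R^X$. Then
$$\mathfrak g(\zeta)=\sum_j\frac{\xi_j\xi_j^T}{x_j-\zeta},\qquad \xi_j=\sqrt n\,(\Pi B^T\psi_j,\ \psi_j|_X).$$
Because $E$ is uniform, the measures $\sum\delta_{x_j}$ and $\sum\|\xi_j\|^2\delta_{x_j}$ have bounded intensities. This gives tightness. It also shows that the terms with $|x_j|>R_0$ contribute $O_k((|\zeta|+h)/R_0)$ in mean to $\mathfrak g(\zeta)-\mathfrak g(ih)$, for $R_0\ge2(|\zeta|+h)$.

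*The value at infinity.* Apply Lemma 5(ii) and (iv) at a large fixed stage $K>k$, and close the graph using (4). By (2), $\|W_x\|^2$ is $O(K/h)$ on average over $x$. Let $n$, then $h$, then $K$ tend to infinity. By (15), $\mathfrak g(ih)$ tends in probability to a block diagonal matrix. Its block on $\mathcal K$ is
$$g=m_d(1+\omega\sigma_0)=(1/m+\sigma_0/\sqrt q)^{-1},$$
and its block on $X$ is the tree Green's function on each of the two balls.

*The values on the last edges.* At stage $K_2$, take $M=\big(B^T(A_\Gamma/\sqrt q-E)^{-1}B\big)^{-1}$, which exists for almost every $E$. Then $\widehat G=B^TG^0B$, with $G^0$ as in Lemma 4. The matrix $S$ of Section 4 differs from that of Section 2 by a matrix of bounded rank and norm. By Lemma 5(i) and (iii), the hypotheses of Proposition 7 hold with probability tending to one.

For $\varphi=\sqrt n\,B^T\psi_j$, the eigenvalue equation gives
$$\widehat G(M+\sigma/\sqrt q)\varphi=\sqrt n\,(\lambda_j-E)B^TG^0\psi_j .$$
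The norm of the left side is comparable to the distance from $(\varphi,\sigma\varphi)$ to $\mathcal L$. The norm of the right side is $O(|x_j|(\operatorname{Im}\operatorname{tr}G^0/n)^{1/2})$. This is tight, since $G^0$ is a compressed resolvent of the graph with trees attached, so that $\int\operatorname{Im}\operatorname{tr}G^0\,dE\le\pi n$. Also $\sum_{|x_j|\le R_0}\|\varphi\|^2$ has mean $O(R_0K_2)$.

So Proposition 7 applies to the eigenvectors with $|x_j|\le R_0$. Condition on the completed graph, on $E$ and on $X$. The $\mathcal K$-components of these $\xi_j$ are then asymptotically centered Gaussian, with covariance $\operatorname{Im}g\otimes\Sigma$. The mean has been removed by $\Pi$.

Put $a=(\operatorname{Im}g)^{1/2}$ and $\mathfrak G=a^{-1}(\mathfrak g_{\mathcal K\mathcal K}-\operatorname{Re}g)a^{-1}$. The preceding paragraphs show that the limit law of $(\mathfrak G,\mathfrak g_{X\mathcal K}a^{-1})$ is invariant under the orthogonal group of $\mathcal K$. They also show that $\mathfrak G(ih)\to i$ as $h\to\infty$.

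*The group.* Let $Z=\bar g/|g|$. Since $(G^{\rm a})^{-1}=H-E-\zeta/n-B\bar g^{-1}\Pi B^T$, the resolvent identity gives
$$U=Z\,\frac{\mathfrak G-i}{\mathfrak G+i}\,Z,\qquad \mathsf W_X=-(\operatorname{Im}m)^{-1/2}\mathfrak g_{X\mathcal K}a^{-1}(\mathfrak G+i)^{-1}Z.\tag{16}$$
So the law is invariant under $Z\,SO(k)Z^{-1}$, the stabilizer in $SU(k)$ of the symmetric matrix $Z^2$. It is also invariant under permutations of the stubs, because $(U,\mathsf W_X)$ depends only on the labeled graph $\Gamma$.

Now $Z^2=(\bar m+\sigma_0/\sqrt q)/(m+\sigma_0/\sqrt q)=\beta_0+\beta_1\sigma_0$, with $\beta_1\ne0$. A permutation that changes $\sigma_0$ therefore conjugates this stabilizer to a different one. The subalgebra $\mathfrak{so}(k)$ is maximal in $\mathfrak{su}(k)$, since its complement is an irreducible representation. Hence the two stabilizers generate $SU(k)$. ∎

### 5.2. The point process

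Fix $R_0\ge1$. Let $\mathcal A$ be the event that Lemma 5 applies at the real point $E$ at stage $k+1$. By (15), its probability tends to one as $n\to\infty$ and then $k\to\infty$. In this subsection and the next, $o(1)$ refers to this order of limits.

The resolvent identity gives
$$m_dW=\mathsf W(0)\big(1+\beta(U(0)-1)\big)^{-1},\qquad \beta=\frac{m(1-1/q)}{2i\operatorname{Im}m}.$$
The factor on the right and its inverse are bounded. On $\mathcal A$, Lemma 5(ii), (1) and (2) therefore give
$$\|G^{\rm a}(0)\|_2\lesssim nk^{-1/4},\qquad \|\mathsf W(0)\|_2^2\asymp n .$$
Thus $G^{\rm a}$ is analytic for $|\zeta|\le ck^{1/4}$. For real $|x|\le R_0$, the matrix $U(x)$ is unitary, and $\mathsf W=\overline{\mathsf W}U$. Moreover $\mathsf Q=-iU^*U'=2(\operatorname{Im}m)\mathsf W^*\mathsf W/n$ satisfies
$$\mathsf Q\ge0,\quad \|\mathsf Q\|_2\lesssim k^{-1/4},\quad \operatorname{tr}\mathsf Q(x)=t+O(R_0k^{-1/4}),\tag{17}$$
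where $t=\operatorname{tr}\mathsf Q(0)\asymp1$.

Pass to a subsequential limit, jointly with the point process $\mathcal X=\sum\delta_{x_j}$. Let $\mathcal A'\supset\mathcal A$ be the event that the limit $(U,\mathsf W_X)$ extends analytically to $|\zeta|<2R_0$ and has the properties just listed. This event is $SU(k)$-invariant. We work on it, conditionally on $E$ and on the orbit.

Put $\widetilde U=Z^{-1}UZ^{-1}$. By (16), the zeros of $\det(\widetilde U-1)$ are poles of $\mathfrak G$, and hence points of $\mathcal X$. This determinant is not identically zero, because $U(ih)\to0$. On $\mathcal A$, Hurwitz's theorem shows that every point of $\mathcal X$ in the window is such a zero, with the same multiplicity.

For real $x$, factor $\widetilde U(x)=\mathsf Y\mathsf Y^T$ with $\mathsf Y$ unitary. The matrices
$$\widetilde{\mathsf Q}=-i\mathsf Y^{-1}\widetilde U'\mathsf Y^{-T},\qquad \mathsf w=\mathsf W_XZ^{-1}\overline{\mathsf Y}$$
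are real, and $\widetilde{\mathsf Q}$ is unitarily equivalent to $\mathsf Q$. Lemma 8 has two consequences.

(A) If $\vartheta$ is independent and uniform on $[0,4\pi/k]$, then $e^{i\vartheta}\widetilde U(x)$ has the law of the Circular Orthogonal Ensemble (COE). Also, the law of $\widetilde U(\cdot)$ is invariant under multiplication by $k$th roots of unity.

(B) Given $\widetilde U(x)$, the pair $(\widetilde{\mathsf Q},\mathsf w)$ is invariant under $(O\widetilde{\mathsf Q}O^T,\mathsf wO^T)$ for $O\in SO(k)$. To see this, act on $\widetilde U$ by $\mathsf YO\mathsf Y^{-1}$, which fixes $\widetilde U(x)$.

We first identify $t$. By (1), $\operatorname{Im}G=(\operatorname{Im}m)\,\mathsf W\mathfrak p(U)\mathsf W^*$ at $\zeta=0$, where
$$\mathfrak p(u)=q^{-1}|1+\beta(u-1)|^{-2}.$$
Since $|1-\beta|^2-|\beta|^2=1/q$, the function $\mathfrak p$ is bounded on the unit circle and has mean one. The invariance in Lemma 8 makes $U(0)$ a rotation of a COE matrix, so $\operatorname{tr}\mathfrak p(U)/k=1+o(1)$ in probability. By (B) and (17),
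$$\tfrac2n\operatorname{Im}\operatorname{tr}G=\operatorname{tr}\mathfrak p(U)\mathsf Q=t+o(1),\qquad \operatorname{Im}G_{XX}=(\operatorname{Im}m)\mathsf w\mathsf w^T+o(1).\tag{18}$$
Lemma 5(ii) now gives $t=2\pi\rho(E)+o(1)$.

Let $\vartheta_i(x)$ be analytic branches of the eigenphases of $\widetilde U(x)$, with real unit eigenvectors $v_i$. Then
$$\vartheta_i'=u_i^T\widetilde{\mathsf Q}u_i\ge0,\qquad u_i=e^{-i\vartheta_i/2}\mathsf Y^Tv_i .$$
The vector $u_i$ is a real unit vector determined by $\widetilde U(x)$. By (B) we may treat it as uniform on the sphere. So $\vartheta_i'$ has conditional mean $\operatorname{tr}\mathsf Q/k$ and standard deviation $O(\|\mathsf Q\|_2/k)$. Integrating in $x$ and using (17),
$$\mathbb E\sum_i\sup_{|x|\le R_0}\Big|\vartheta_i(x)-\vartheta_i(0)-\frac{tx}k\Big|\lesssim R_0^2k^{-1/4}.$$

The left side is unchanged when $\widetilde U$ is multiplied by a $k$th root of unity. By (A), a phase with error $\epsilon_i$ comes within $O(R_0/k+\epsilon_i)$ of zero for only a fraction $O(R_0/k+\epsilon_i)$ of these rotations. So with probability $1-o(1)$, every phase that crosses zero in the window, or is predicted to do so, has error $o(1/k)$. Hence the points of $\mathcal X$ in the window are
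$$-k\vartheta_i(0)/t+o(1),\qquad \vartheta_i(0)\in(-\pi,\pi].$$

The COE eigenphases, multiplied by $k/2\pi$, converge to $\mathrm{Sine}_1$ [19]. By (A), an independent random translate of $\mathcal X$ is therefore $\mathrm{Sine}_1$ scaled to intensity $\rho(E)$. But $\mathcal X$ is stationary given $E$, since shifting $E$ by $O(1/n)$ changes its law by $o(1)$. So $\mathcal X$ itself has this law.

This limit includes the average over the random matching, which we now remove. The process $\mathrm{Sine}_1$ is ergodic, since its correlation functions factor at large separation [19]. So the average of a bounded continuous local statistic over a long microscopic window is close in mean to its $\mathrm{Sine}_1$ value. Averaging over $E$ gives:
$$\text{the conclusion of Theorem 2 holds in probability over the matching.}\tag{19}$$

By McKay's law [18], the mean number of points in a window converges to that of the limit. Hence these numbers are uniformly integrable. The statement about gaps follows, since the Palm distributions then converge.

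### 5.3. Gaussian waves

At a zero $x$ of $\vartheta_i$, the corresponding eigenvector of $H$ is proportional to $\mathsf WZ^{-1}v_i$. This vector has squared norm $n\vartheta_i'/(2\operatorname{Im}m)$. Hence
$$\sqrt n\,\psi|_X=\pm(2\operatorname{Im}m/\vartheta_i')^{1/2}\,\mathsf wu_i.\tag{20}$$

The bound on $\|G^{\rm a}(0)\|_2$ shows that $\mathsf W_X(x)=\mathsf W_X(0)+o(1)$ on $[0,1]$, in probability. By (18) and Lemma 5(ii), the matrix $2(\operatorname{Im}m)\mathsf w\mathsf w^T/t$ is therefore within $o(1)$ of the covariance of two independent copies of $\mathcal W_E$. This holds on an orbit-invariant event $\mathcal A''\subset\mathcal A'$ of probability $1-o(1)$.

Let $\mathcal F$ be the product, over the two balls, of $F-\mathbb EF(\mathcal W_E)$, averaged over the sign in (20). Let $\mathcal F_i(x)$ be its value on the right side of (20). On $\mathcal A''$, property (B) and the Gaussian limit of projections of a uniform unit vector give
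$$\mathbb E[\vartheta_i'\mathcal F_i\mid\widetilde U(x)]=o(1)\,\mathbb E[\vartheta_i'\mid\widetilde U(x)].$$
Now use the identity
$$\sum_{\text{zeros in }[0,1]}\mathcal F_i=\lim_{\delta\to0}\frac1{2\delta}\int_0^1\sum_i\mathbf 1\{|\vartheta_i|<\delta\}\,\vartheta_i'\mathcal F_i\,dx,$$
with phases taken modulo $2\pi$. The integrals are $O(k)$, uniformly in $\delta$. By dominated convergence, the mean of the left side on $\mathcal A''$ is $o(1)$ times the mean number of zeros. Uniform integrability disposes of the complement of $\mathcal A\cap\mathcal A''$.

Finally, the two balls are independent. So averaging $\mathcal F$ over them gives the mean of the squared deviations in Theorem 3 for $\psi_j$ and $-\psi_j$. Therefore
$$\text{the conclusion of Theorem 3 holds in probability over the matching.}\tag{21}$$

### 5.4. Choice of the last matching

*Proof of Theorems 2 and 3.* There are fewer than $n$ matchings of the last $K_2$ stubs. Fix a countable, convergence-determining list of bounded computable statistics for the two theorems. Use Laplace functionals averaged over rational intervals, and the sums in Theorem 3 for a countable family of functions $F$.

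For each matching, compute the first $j_n$ statistics to accuracy $1/j_n$, where $j_n\to\infty$ slowly enough that the time is polynomial. An eigenvector whose eigenvalue is $n^{-2}$-separated from the others can be approximated in polynomial time. The remaining eigenvectors may be assigned any bounded value, since they number $o(n)$ whenever the conclusion of Theorem 2 holds.

Compare the resulting vectors of statistics in a bounded product metric. In phase 3, output a matching whose vector has the least total distance to all the others. By (19) and (21), all but a vanishing fraction of the vectors are within $o(1)$ of the limit. By the triangle inequality, so is the chosen one. ∎
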